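\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\GG}{\mathbb G}
\newcommand{\bD}{\mathbf D}
\newcommand{\bU}{\mathbf U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
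\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\ad}{ad}

\title{On the locality of completed cohomology at bad places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the completed cohomology of compact unitary Shimura varieties of signature $(n-1,1)$ at the places of bad reduction, including those above the coefficient prime $p$. We construct analogues of Flach's classes in every rank. They yield an equivariant connection on completed cohomology along the Galois deformations that are trivial at the bad places. Fix a global residual representation with large image and a coefficient field of ramification index less than $p-1$. We deduce that the Banach representation obtained by patching depends only on the local Galois representations at the bad places.
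\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The behaviour of a Shimura variety at a bad place is expected to be governed by local data. The meaning of this principle depends on whether the residue characteristic of the place equals the prime $p$ used for the coefficients.

Suppose first that the two primes differ. At parahoric level the principle is a conjecture of Kottwitz on nearby cycles, proved by Haines and Ng\^o \cite{HN}. Stroh \cite{St} combined it with Morel's weight truncations to treat the boundary of Siegel varieties, and thereby expressed the semisimple local $L$-factor of their intersection cohomology in group-theoretic terms. At arbitrary level, Igusa stacks now separate the local geometry from the global one, for ordinary cohomology \cite{DHKZ} and for intersection cohomology \cite{CHZ}.

Much less is known when the two primes are equal. A global Galois representation $\rho$ then cuts out of completed cohomology a Banach representation of a $p$-adic group. One asks whether it depends only on the restrictions of $\rho$ to the bad decomposition groups. For modular curves this follows from Emerton's local-global compatibility \cite{Em}, which uses the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$. For $\GL_n$ over any $p$-adic field, Caraiani, Emerton, Gee, Geraghty, Pa\v sk\=unas and Shin \cite{Six} define a candidate correspondence by Taylor--Wiles patching. It depends a priori on a global residual representation, on the auxiliary primes, and on the values of the patching variables. Several invariants are known to be local, notably for $\GL_2$ \cite{EGS,DL}. The locality of the representation itself is a basic question of the subject; see \cite{Seven} for a recent discussion.

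In this article we remove the dependence on the auxiliary primes and on the patching variables, in every rank, for coefficient fields of small ramification. We work with compact unitary Shimura varieties of signature $(n-1,1)$ over a totally real field $F$. Let $S$ be the set of bad places, which contains those above $p$, and let $G$ be the product of the local groups at $S$. A split place $v\in S$ contributes a factor $\GL_n(F_v)$. We assume $p>\max(n+1,5)$ and fix a global residual representation $\bar r$ with large image. No condition is placed on the fields $F_v$ or on the restrictions of $\bar r$ for $v\in S$.

A deformation $\rho$ of $\bar r$ to a finite ring $A$, possibly ramified at Taylor--Wiles primes, cuts out an $A[G]$-module $M(\rho)$. Our main result, Theorem \ref{main}, says that $M(\rho)\simeq M(\rho')$ when $\rho$ and $\rho'$ are congruent modulo an ideal with nilpotent divided powers, the congruence lifts to an isomorphism at each place of $S$, and the Taylor--Wiles primes are sufficiently close to $1$. Let $\cO$ be the ring of integers of a coefficient field of ramification index less than $p-1$. Its maximal ideal has divided powers, so the congruence is automatic. Corollary \ref{banach} therefore attaches a well-defined Banach representation of $G$ to every family of local deformations over $\cO$. It computes the Hecke eigenspaces of completed cohomology and the fibres of the patched module. We do not prove independence of $\bar r$; the limits of the result are listed in Remark \ref{limits}.

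The proof uses the bad reduction of the variety at primes different from $p$. The Chern class of the Hodge line bundle is Hecke equivariant. It acts trivially on the localized cohomology, which lies in a single degree, but it acts nontrivially in the equivariant derived category. Part \ref{flach} extracts a Galois cohomology class from such an operator. After preparations in Parts \ref{varieties} to \ref{decomposition}, we compute this class at the Taylor--Wiles primes in Part \ref{lefschetz}, by means of nearby cycles on the ordinary locus. The answer involves exactly the self-extensions that measure the variation of $M(\rho)$ with $\rho$. In Part \ref{reciprocity}, the reciprocity law of class field theory shows that this variation vanishes along deformations that are trivial at $S$. Part \ref{locality} integrates the resulting connection.

The idea of controlling deformations by such a class is due to Flach \cite{Fl}, who built his classes from modular units. Mazur organized them into a derivation of the Hecke algebra; see \cite{We}. As far as we know, the construction from the Chern class and the application to locality are new.

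\section{Extensions of degree two and Flach classes}\label{flach}

This part is purely algebraic and has its own notation. Let $\cP$ be a commutative ring killed by a power of $p$, let $G$ be a locally profinite group, and let $\Gamma$ be a profinite group. All modules are smooth for the groups acting on them. Write $\bD$ for the derived category of $\cP[G]$-modules; $\Ext$ groups are taken in $\bD$.

Let $H,H'$ be $\cP[\Gamma\times G]$-modules and $L:H\to H'[2]$ a morphism in the derived category of such modules. Complete it to a triangle
\[
H'[1]\longrightarrow C\longrightarrow H\xrightarrow{\ L\ }H'[2].
\]
Suppose that $L$ becomes zero in $\bD$. The sections $s$ of $C\to H$ in $\bD$ then form a torsor under $\Ext^1(H,H')$, on which $\Gamma$ acts.

\begin{definition}
The \emph{Flach class} $\kappa(L)$ is the class of the cocycle $\gamma\mapsto\gamma s\gamma^{-1}-s$ of the abstract group $\Gamma$ with values in $\Ext^1(H,H')$.
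\end{definition}

This class is functorial in $H$, $H'$ and $\Gamma$, and additive in $L$. In group cohomology it is the usual Hochschild--Serre map.

To discuss continuity, call \emph{test complex} a complex $\cW=[\cW_1\to\cW_0]$ in degrees $-1,0$ whose terms are finite sums of compact inductions $\mathrm{ind}_K^G\cP$, with $K$ compact open. Let $C$ be a bounded below complex of injective $\cP[\Gamma\times G]$-modules. Its terms are $K$-acyclic, so $\Hom_\bD(\cW,C)$ consists of homotopy classes of maps of complexes. Hence $\Gamma$ acts smoothly on this group. Moreover $\Hom_\bD(\cW,-)$ commutes with uniformly bounded below filtered colimits, as $H^i(K,-)$ does. A module is \emph{admissible} if its $K$-invariants are finite for all $K$.

\begin{lemma}\label{phantom}
An extension $0\to\Pi\to Y\to\Pi'\to0$ of admissible modules splits if its class vanishes after pullback along every map from a test complex to $\Pi'$.
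\end{lemma}

\begin{proof}
The module $\Pi'$ is a filtered colimit of finitely presented modules $H^0(\cW)$. Each map $H^0(\cW)\to\Pi'$ lifts to $Y$ by hypothesis. It has finitely many lifts because $Y$ is admissible. A cofiltered limit of nonempty finite sets is nonempty, and an element of the limit is a section.
\end{proof}

Now let $R$ be a quotient of $\cP$ that is complete, local and noetherian with finite residue field. Let $\rho:\Gamma\to\GL_n(R)$ be continuous, and write $(1)$ for the twist by a fixed continuous character $\Gamma\to\Z_p^\times$. Let $\Pi$ be an admissible $R[G]$-module whose groups $H^1(K,\Pi)$ are finite. Put $H=\rho\otimes_R\Pi$ and $\fX=\Ext^1(\Pi,\Pi)$. For a map $f:\cW\to\Pi$ from a test complex, let $\fX_f$ be the image of $\fX$ in $\Hom_\bD(\cW,\Pi[1])$. It is an $R$-module of finite cardinality.

\begin{proposition}\label{formal}
Assume $H^0(\Gamma,\ad\bar\rho(1))=0$. Then every $L:H\to H(1)[2]$ becomes zero in $\bD$, and $\kappa(L)$ has coefficients in $\ad\rho(1)\otimes_R\fX$. The induced cocycle $\kappa_f$ with values in $\ad\rho(1)\otimes_R\fX_f$ is continuous. It vanishes on every $\gamma$ that acts trivially on $H$ and on $\Hom_\bD(\cW,C)$.
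\end{proposition}

\begin{proof}
As $\cP\to R$ is onto, the two actions of $R$ on $\Ext^i(\Pi,\Pi)$ agree. Therefore
\[
\Ext^i(H,H(1))=\ad\rho(1)\otimes_R\Ext^i(\Pi,\Pi)
\]
as $\Gamma$-modules. Choose finitely many $\gamma_j$ such that $(\gamma_j-1)_j:\ad\rho(1)\to\bigoplus_j\ad\rho(1)$ is residually injective. This map of finite free modules is split injective, so the displayed groups have no nonzero $\Gamma$-invariants. The image of $L$ in $\Ext^2$ is invariant, hence zero.

The value $\kappa_f(\gamma)$ is $(\gamma s\gamma^{-1}-s)\circ f^{\oplus n}$. It vanishes whenever $\gamma$ fixes both $f^{\oplus n}:\cW^{\oplus n}\to H$ and $s\circ f^{\oplus n}$. Such $\gamma$ form an open subgroup, which gives the last two assertions.
\end{proof}

\section{Unitary Shimura varieties}\label{varieties}

\subsection{The varieties}
Fix $n\geq2$, a prime $p>\max(n+1,5)$ and a finite field $k$ of characteristic $p$. Put $W=W(k)$ and $d=n-1$. Let $F\neq\Q$ be totally real and $E=FE_0$, with $E_0$ imaginary quadratic. Let $V$ be a hermitian space of dimension $n$ over $E$, of signature $(n-1,1)$ at one real place of $F$ and $(n,0)$ at the others. Put $\bU=\mathrm U(V)$ and fix a lattice in $V$.

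Let $S$ consist of the places of $F$ above a finite set of primes. We require this set to contain $2$, $p$, the primes ramified in $E$, and the primes where the lattice is not self-dual. For $v\notin S$ let $K_v$ be the stabilizer of the lattice. Call a finite place $v\notin S$ \emph{simple} if it splits in $E$ and $F_v=\Q_q$ for a prime $q$. Each $w\mid v$ then identifies $\bU(F_v)$ with $\GL(V_w)\simeq\GL_n(\Q_q)$. Put
\[
G=\prod_{v\in S}\bU(F_v),\qquad \GG=G\times{\prod_{v\text{ simple}}}'\,\bU(F_v).
\]
The level at all other places will be $K_v$. Each sufficiently small compact open subgroup $K\subset\GG$ gives a smooth projective Shimura variety $X_K$ of dimension $d$ over $E$. The group $\GG$ acts on the tower $X_\infty$. We use equivariant \'etale sheaves on this tower as in \cite[\S1]{Pi}. Cohomology of varieties is always geometric.

\subsection{Integral models}
The variety $X_K$ is the quotient, by a free action of a finite class group, of a moduli space of pairs $(\mathcal A_0,\mathcal A)$ of polarized abelian schemes with $\cO_E$-action \cite[\S\S3--4]{RSZ}. Here $\mathcal A_0$ has complex multiplication, and the level structure is on the homomorphisms between the two Tate modules. We take the CM type to be induced from $E_0$. We normalize it so that the structural embedding of $E$ occurs once in $\Lie\mathcal A$ and does not occur in $\Lie\mathcal A_0$. The corresponding line in $\Lie\mathcal A$, divided by the corresponding line in $H_1^{\mathrm{dR}}(\mathcal A_0)$, descends to a $\GG$-equivariant line bundle $\omega$ on $X_\infty$.

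We quote the following from \cite[\S5]{Ko}, \cite[III.4]{HT} and \cite[\S4]{RSZ}, after division by the class group.

\begin{proposition}\label{models}
Let $v\notin S$ be a finite place and $w\mid v$.

\emph{(i)} The tower with level $K_v$ at $v$ has smooth projective models over $\cO_{E_w}$. The bundle $\omega$ extends to them, as does the action on the tower and on $\omega$ of the factors of $\GG$ away from $v$.

\emph{(ii)} Suppose $v$ is simple. The models carry a $q$-divisible group $\cB$ of dimension one and height $n$, with $\Lie\cB=\omega$. Drinfeld level structures on $\cB$ give projective models for all principal levels at $v$. The group $\GL(V_w)$ acts on their tower through quasi-isogenies of $\cB$. In the special fibre, Frobenius is given by the isogeny $\cB\to\cB^{(q)}$, with transport of the level structures.
\end{proposition}

In (ii) the group $\mathcal A_0[w^\infty]$ is \'etale, and $\cB$ is $\mathcal A[w^\infty]$ twisted by the dual of its Tate module. The \emph{ordinary locus} of the special fibre is the open set where the connected part $\cB^0$ has height one. It is affine, being the nonvanishing locus of the Hasse invariant, a section of an ample line bundle.

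\subsection{Galois representations}\label{galois}
We normalize $\Art$ so that uniformizers give geometric Frobenius elements. For a finite set $\Sigma$ of simple places, let $\TT^\Sigma$ be the tensor product over $W$ of the spherical Hecke algebras at the other simple places. For $w$ above a simple place, let $h_w$ be the Hecke polynomial whose value on an unramified representation $\pi$ of $\GL(V_w)$ is the Frobenius polynomial of the parameter of $\pi^\vee\otimes|\det|^{(1-n)/2}$. If $K$ is hyperspecial outside $S\cup\Sigma$, the following facts are known.

(a) The algebra $\TT^\Sigma$ acts semisimply on $H^*(X_K,\bar\Q_p)$. To each eigensystem is attached a representation $\rho:\Gal_E\to\GL_n(\bar\Q_p)$ with Frobenius polynomials $h_w$, with distinct Hodge--Tate weights, and with $\rho^c\simeq\rho^\vee(1-n)$. This combines Matsushima's formula, base change \cite{Sh} and \cite{CH}.

(b) For almost all such $w$, one has $h_w(\mathrm{Frob}_w)=0$ on $H^*(X_K,\bar\Q_p)$. This is the congruence relation; see \cite{Wed} for PEL type and \cite{DHKZ} for abelian type.

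Fix a maximal ideal $\fm\subset\TT^\emptyset$ with residue field $k$, occurring in the cohomology at some level that is hyperspecial outside $S$. We also write $\fm$ for its intersection with $\TT^\Sigma$. Assume that it corresponds to a representation $\bar r:\Gal_E\to\GL_n(k)$ unramified outside $S$, and that for some subfield $k'\subset k$
\begin{equation}\tag{H}
\SL_n(k')\subset\bar r(\Gal_E)\subset k^\times\GL_n(k'),\qquad\zeta_p\notin E.
\end{equation}
Extend $\bar r$ to a homomorphism from $\Gal_F$ to the group $\mathcal G_n(k)$ of \cite[\S2.1]{CHT}. Lifts and deformations, local or global, will be $\mathcal G_n$-valued, with a fixed multiplier whose restriction to $\Gal_E$ is the $(1-n)$-th power of the cyclotomic character. Global deformations thus correspond to deformations on $\Gal_E$ satisfying $\rho^c\simeq\rho^\vee(1-n)$. Write $\ad$ for the residual adjoint representation of $\Gal_F$.

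\subsection{Taylor--Wiles places}
A simple place $v$ is a \emph{Taylor--Wiles place of level} $N\geq1$ if $q\equiv1\pmod{p^N}$ and $\bar r(\mathrm{Frob}_w)$ has $n$ distinct eigenvalues in $k$. For a finite set $Q$ of such places, let $R_Q$ be the universal ring for deformations unramified outside $S\cup Q$. Let $\rho_Q$ be the universal representation of $\Gal_E$.

For $w\mid v\in Q$, the tame relation shows as usual that the restriction of $\rho_Q$ to the decomposition group $\Gamma_w$ is a sum of characters $\psi_{w,1},\dots,\psi_{w,n}$. We fix their residual ordering once and for all, so that $\psi_{w,i}$ and $\psi_{w^c,i}$ correspond under conjugate duality. We also fix an orthogonal decomposition of the lattice at $v$ into pieces of rank one. It gives lines $V_{w,i}\subset V_w$, a torus $T_v=\prod_iT_{v,i}$, and a Borel subgroup $T_v\mathsf N_v$. Write $t_{w,i}\in\Q_q^\times$ for the eigenvalue of $t\in T_v$ on $V_{w,i}$. Thus $t_{w^c,i}=t_{w,i}^{-1}$. If $v$ has level $m$, the character
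\begin{equation}\label{psi}
\psi:T_v\to(R_Q/p^m)^\times,\qquad\psi(t)=\prod_i\psi_{w,i}(\Art t_{w,i})^{-1}
\end{equation}
is therefore the same for both places $w\mid v$. Its reduction $\bar\psi$ is unramified and regular, and its Weyl orbit is the Satake parameter of $\fm$ at $v$.

Call $Q$ \emph{sufficient} if $H^1(\Gal_{F,S},\ad(j))\to\bigoplus_{v\in Q}H^1(F_v,\ad(j))$ is injective for $j=0,1$. The same then holds with $\Gal_{F,S\cup Q}$, because a class trivial at $Q$ is unramified there. Any larger set is again sufficient.

\begin{lemma}\label{chebotarev}
For every $N$ there are infinitely many Taylor--Wiles places of level $N$, and some finite set of them is sufficient.
\end{lemma}

\begin{proof}
Let $\Omega$ be the field cut out by $\bar r$ over $E(\zeta_{p^N})$. The commutator subgroup of $\Gal(\Omega/E)$ is $\SL_n(k')$. As $p>n+1$, it contains a diagonal matrix $\gamma$ with distinct entries. The degree one places of $E$ with Frobenius $\gamma$ prove the first assertion.

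We claim that $H^1(\Gal(\Omega/F),\ad(j))=0$. For the summand $\mathfrak{sl}_n$, this follows from the vanishing of $H^0$ and $H^1$ of $\SL_n(k')$ in $\mathfrak{sl}_n$ \cite{CPS}. On the scalars, $\Gal_F$ acts by a character that is nontrivial because $\zeta_p\notin E$. The group $\Gal(\Omega/E(\zeta_{p^N}))$ has no quotient of order $p$, and $\Gal(E(\zeta_{p^N})/F)$ is abelian. This proves the claim for the scalars.

A nonzero class $c$ thus has nonzero restriction to $\Gal_\Omega$. The span of $c(\Gal_\Omega)$ is Galois stable, so it contains $\mathfrak{sl}_n$ or the scalars. It is therefore not contained in $(\gamma-1)\ad(j)$. Hence some lift $\sigma$ of $\gamma$ has $c(\sigma)\notin(\sigma-1)\ad(j)$, and Chebotarev's theorem gives a Taylor--Wiles place of level $N$ where $c$ is nonzero. There are only finitely many classes $c$.
\end{proof}

\section{Nearby cycles and the ordinary locus}

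Put $\Lambda=W/p^m$. Until Part \ref{locality}, Taylor--Wiles places have level $m$. Thus $q=1$ in $\Lambda$, and all modulus characters are trivial. The results of this part are variants of those in \cite{Bo,CS} and \cite[\S5]{KT}. We prove them in the form we need.

Fix a Taylor--Wiles place $v$. Let $T'_v$ be the largest compact subgroup of $T_v$ of pro-order prime to $p$. Then $T_v/T_v'=\Z^n\times\Delta_v$, where $\Delta_v$ is a finite $p$-group. On smooth $\Lambda[\bU(F_v)]$-modules define the exact functor
\[
\cJ_v(C)=(C_{\mathsf N_v})^{T'_v}\otimes_{\Lambda[T_v/T_v']}\Lambda[T_v/T_v']^\wedge_{\bar\psi}.
\]
Let $\mathcal H$ be the spherical Hecke algebra at $v$ over $\Lambda$, and $\mathcal H^\wedge$ its completion at the orbit of $\bar\psi$.

\begin{lemma}\label{jacquet}
For a bounded below complex $C$ there is a natural isomorphism
\[
H^*(\Delta_v,\cJ_vC)\simeq H^*(K_v,C)\otimes_{\mathcal H}\mathcal H^\wedge.
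\]
In particular, $\cJ_vC$ is acyclic if and only if the right side vanishes.
\end{lemma}

\begin{proof}
Let $I_v$ be the Iwahori subgroup, and $I'_v$ its normal subgroup of pro-order prime to $p$ with quotient $\Delta_v$. The module $(C_{\mathsf N_v})^{T'_v}$ is obtained from $C^{I'_v}$ by inverting the operators $[I'_vtI'_v]$ for $t$ contracting $\mathsf N_v$. These are already invertible, since $q$ is a unit. The left side is thus $H^*(I_v,C)\otimes_{\Lambda[\Z^n]}\Lambda[\Z^n]^\wedge_{\bar\psi}$.

As $q=1$, the Iwahori--Hecke algebra is $\Lambda[\Z^n\rtimes S_n]$. As $n!$ is a unit, $H^*(K_v,C)=H^*(I_v,C)^{S_n}$. Finally, $\Lambda[\Z^n]\otimes_{\mathcal H}\mathcal H^\wedge$ is the product of the completions at the $n!$ conjugates of $\bar\psi$, which $S_n$ permutes simply transitively. This gives the isomorphism. For the last assertion, the lowest nonzero cohomology group of $\cJ_vC$ would have nonzero invariants under the $p$-group $\Delta_v$.
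\end{proof}

Fix $w\mid v$. Let $\cU_\infty$ be the tower of tubes over the ordinary loci, inside the adic spaces attached to the $X_{K,E_w}$. It is stable under $\GG$.

\begin{proposition}\label{ordinary}
The map $\RG_c(\cU_\infty,\Lambda)\to\RG(X_\infty,\Lambda)$ becomes an isomorphism after applying $\cJ_v$.
\end{proposition}

\begin{proof}
We may fix a finite level away from $v$. Let $Y_\infty$ be the tower of nonordinary loci and $Y_0$ its term of level $K_v$. By \cite[\S3.5]{Hu}, the cone of our map is $C=\RG(Y_\infty,\mathrm R\Psi\Lambda)$. It receives an equivariant map from $C'=\RG(Y_\infty,\Lambda)$. The composite
\[
H^*(Y_0,\Lambda)\to H^*(K_v,C')\to H^*(K_v,C)=H^*(Y_0,\mathrm R\Psi\Lambda)
\]
is bijective, because the model of level $K_v$ is smooth. The second arrow is therefore onto. By Lemma \ref{jacquet} it suffices to show that $\cJ_vC'$ is acyclic.

Consider the stratum of $Y_\infty$ where $\cB^0$ has height $h\geq2$. The kernel of the Drinfeld structure maps it equivariantly to the set of $h$-planes in $V_w$. Its compactly supported cohomology is thus parabolically induced from that of a fibre. The subgroup $\GL_h(\Z_q)$ acts trivially on the reduced fibre. Hence so does its normal closure in $\GL_h(\Q_q)$, which contains $\SL_h(\Q_q)$. By the geometric lemma, the Jacquet module of the induced representation has a finite filtration such that, on each graded piece, the diagonal torus of some coordinate subgroup $\SL_h$ acts trivially. The regular character $\bar\psi$ is nontrivial on these tori, so $\cJ_v$ kills the induced representation.
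\end{proof}

\begin{corollary}\label{middle}
If $K$ is hyperspecial outside $S\cup\Sigma$, the localization at $\fm\subset\TT^\Sigma$ of $H^i(X_K,\Lambda)$ vanishes for $i\neq d$. The module $H^d(X_K,W)_\fm$ is torsion free, with reduction $H^d(X_K,\Lambda)_\fm$.
\end{corollary}

\begin{proof}
It suffices to prove the vanishing for $\Lambda=k$. Choose a Taylor--Wiles place outside $\Sigma$. The preceding proof shows that $H^i(X_K,k)_\fm$ maps to zero in $H^i(Y_0,k)$. It therefore comes from the compactly supported cohomology of the ordinary locus. That locus is smooth and affine, which gives the vanishing for $i<d$. Only the regularity of $\bar\psi$ was used, so the same holds for $\bar\psi^{-1}$. Poincar\'e duality then treats $i>d$.
\end{proof}

\section{Decomposition of the cohomology}\label{decomposition}

Let $Q$ be a finite set of Taylor--Wiles places and put $R=R_Q/p^m$. Choose a \emph{free} abelian group $Z$ with finite basis $(z_j)$ and a surjection $Z\to\prod_{v\in Q}T_v/T'_v$. Let $\cP$ be the completion of $\Lambda[Z]$ at $\bar\psi$. The characters \eqref{psi} define a homomorphism $\psi:\cP\to R$. It is onto when $Q$ is sufficient, since a first-order deformation along which $\psi$ is constant is trivial at $Q$.

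For a bounded below equivariant complex $\mathcal K$ on $X_\infty$, put
\[
\Phi(\mathcal K)=\Bigl(\cJ_Q\,\RG\bigl(K^Q,\RG(X_\infty,\mathcal K)\bigr)\Bigr)_\fm.
\]
Here $K^Q$ is the product of the $K_v$ over simple $v\notin Q$, the functor $\cJ_Q$ is the composite of the $\cJ_v$ for $v\in Q$, and $\fm\subset\TT^Q$. This is a triangulated functor to the derived category of smooth $\cP[\Gal_E\times G]$-modules.

By Corollary \ref{middle} we have $\Phi(\Lambda)=H_Q[-d]$ for a module $H_Q$. By the proof of Lemma \ref{jacquet}, it is a direct summand of
\[
\varinjlim_{K_S\subset G}H^d(X_{K_SI'_QK^Q},\Lambda)_\fm,\qquad I'_Q=\prod_{v\in Q}I'_v.
\]
It is the usual Taylor--Wiles module, with infinite level at $S$. The Hochschild--Serre spectral sequence shows that all the groups $H^i(K_S,H_Q)$ are finite. In particular $H_Q$ is admissible.

The next proof uses arguments of Carayol \cite{Ca} and Nekov\'a\v r \cite{Ne}; compare \cite[\S5]{Sc}.

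\begin{proposition}\label{typic}
The ring $R$ acts on $H_Q$ through the Hecke algebra, and $H_Q=\rho_Q\otimes_R\Pi_Q$ for an admissible $R[G]$-module $\Pi_Q$.
\end{proposition}

\begin{proof}
Fix $K=K_SI'_QK^Q$, and let $\TT_K$ be the image of $\TT^Q_\fm$ in the endomorphisms of $H=H^d(X_K,W)_\fm$. It is reduced and finite flat over $W$. By \ref{galois}(a) and \cite{Ca}, there is a conjugate self-dual lift $\rho_K$ of $\bar r$ to $\TT_K$ with Frobenius polynomials $h_w$.

Let $\mathsf V\subset H\otimes\bar\Q_p$ be an eigenspace, and $\rho$ the attached representation. We claim that $\mathsf V$ is a sum of copies of $\rho$. Let $\mathsf H$ be the Zariski closure of $\Gal_E$ in $\GL_n\times\GL(\mathsf V)$. By \ref{galois}(b) and Chebotarev's theorem, for each $(g,h)\in\mathsf H$ the characteristic polynomial of $g$ kills $h$.

The projection $\mathsf H_1\subset\GL_n$ contains $\SL_n$. Indeed $\mathfrak{sl}_n$ is an irreducible Galois module by (H), and $\Lie\mathsf H_1$ is not scalar because the Hodge--Tate weights are distinct. The kernel $\mathsf U$ of $\mathsf H\to\mathsf H_1$ is unipotent, so we may lift $\mathsf H_1$ to a Levi subgroup. The polynomial identity forces the characters of its diagonal subgroup on $\mathsf V$ to be among the standard ones. Thus $\mathsf V$ is a sum of standard representations of $\mathsf H_1$, and $\Lie\mathsf U\subset\End\mathsf V$ is a sum of trivial and adjoint representations. If it were nonzero, it would contain an element $x\neq0$ commuting with the diagonal subgroup. For $t$ diagonal and regular, the nonsemisimple operator $t\exp x$ would then be killed by a separable polynomial. Hence $\mathsf U=1$, proving the claim.

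As $H$ is torsion free, $\TT_K[\Gal_E]$ acts on it through the surjection onto $M_n(\TT_K)$ given by $\rho_K$. Morita equivalence gives the tensor decomposition. This action of $M_n(\TT_K)$ is faithful, so $\rho_K$ is unramified outside $S\cup Q$ by Proposition \ref{models}(i). We obtain maps $R_Q\to\TT_K$, compatible as $K_S$ varies. It remains to reduce modulo $p^m$, pass to the limit, and take the summand $H_Q$.
\end{proof}

We write $M_Q$ for the Pontryagin dual of $\Pi_Q$.

\section{The Lefschetz operator at Taylor--Wiles places}\label{lefschetz}

Applying $\Phi$ to the equivariant Chern class $c_1(\omega):\Lambda\to\Lambda(1)[2]$ gives a morphism
\[
L:H_Q\longrightarrow H_Q(1)[2]
\]
in the derived category of $\cP[\Gal_E\times G]$-modules. We compute it on $\Gamma_w$, for $w\mid v\in Q$. Signs written $\pm$ depend only on general conventions, and never on $w$ or on an index $i$.

\subsection{The Chern class on the ordinary locus}
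Over $\cU_\infty$, the rational Tate module of $\cB$ is identified with $V_w$, and that of $\cB^0$ is a line in it. This defines an equivariant map $\pi$ from $\cU_\infty$ to the profinite set of lines in $V_w$. Let $P_i$ be the stabilizer of $V_{w,i}$, and $D_i$ the compactly supported cohomology complex of the fibre of $\pi$ over this line. For each $i$ we have
\[
\RG_c(\cU_\infty,\Lambda)=\mathrm{Ind}_{P_i}^{\GL(V_w)}D_i.
\]
Let $\theta_i:\Gamma_w\times P_i\to\Q_q^\times$ be the character of the line $V_{w,i}\otimes\Q_q(-1)$. Let $\lambda_i\in H^2(\Gamma_w\times P_i,\Lambda(1))$ be obtained from its boundary for the sequence
\begin{equation}\label{kummer}
1\to\mu_{p^m}\to\{x\in\bar\Q_q^\times:x^{p^m}\in\Q_q^\times\}\to\Q_q^\times\to1.
\end{equation}
The class $\lambda_i$ is inflated from the pro-$p$ completion of $\Gamma_w\times\GL(V_{w,i})$.

\begin{lemma}\label{igusa}
\emph{(i)} An element $\sigma$ of the Weil group at $w$ acts on $H^*(D_i)$ as the element $t\in T_{v,i}$ with $t_{w,i}=\Art^{-1}(\sigma)^{-1}$.

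\emph{(ii)} Multiplication by $c_1(\omega)$ on $\RG_c(\cU_\infty,\Lambda)$ is induced from $\pm\,\mathrm{id}_{D_i}\otimes\lambda_i$.
\end{lemma}

\begin{proof}
Assertion (i) is the ordinary case of \cite[IV.2]{HT}; we recall the computation. Choose bases of $\Z_q(1)$ and of the lines $V_{w,j}$. A point of the fibre then gives quasi-isogenies $\iota:\mu_{q^\infty}\to\cB^0$ and $(\Q_q/\Z_q)^{n-1}\to\cB/\cB^0$, hence by reduction a point of the Igusa tower. By Serre--Tate theory, the completed local rings of level $q^j$ at geometric ordinary points are power series rings over $W(\bar{\mathbb F}_q)[\zeta_{q^j}]$. The nearby cycles are therefore concentrated in degree zero, and $H^*(D_i)$ is the compactly supported cohomology of the Igusa tower.

Let $\chi_q$ be the $q$-adic cyclotomic character, and suppose that $\sigma$ induces the $a$-th power of arithmetic Frobenius. It replaces $(\cB,\iota)$ by $(\cB^{(q^a)},\chi_q(\sigma)\iota^{(q^a)})$. Transport this back by the Frobenius quasi-isogeny, which is $q^a$ on $\mu_{q^\infty}$ and the identity on $\Q_q/\Z_q$. The only change is that $\iota$ is multiplied by $\chi_q(\sigma)q^{-a}=\Art^{-1}(\sigma)$. Since $\sigma$ acts on cohomology by pullback along $\sigma^{-1}$, we obtain (i).

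For (ii), consider the rank one $\Q_q$-local system $\Hom(\mu_{q^\infty},\cB^0)\otimes\Q$. Taking the derivative at the origin identifies its associated line bundle with $\Lie\cB^0=\omega$. This is compatible with quasi-isogenies, hence with $\GG$. The local system is the pullback by $\pi$ of the tautological line twisted by $\Q_q(-1)$. Finally, \eqref{kummer} is the pullback of the Kummer sequence along $\Q_q^\times\to\mathbb G_m$. Thus $c_1(\omega)=\pm\pi^*\lambda_i$, and the projection formula concludes the proof.
\end{proof}

\subsection{The local Flach class}
Proposition \ref{typic} gives a decomposition $H_Q=\bigoplus_iH_i$ under $\Gamma_w$, with $H_i=\psi_{w,i}\otimes_R\Pi_Q$. Let $L_{ii}:H_i\to H_i(1)[2]$ be the corresponding component of $L|_{\Gamma_w}$.

The actions of $Z$ and $\cP$ commute with $R[\Gal_E]$, so they come from actions on $\Pi_Q$. Let $\xi_j\in\fX=\Ext^1_{\cP[G]}(\Pi_Q,\Pi_Q)$ be the class obtained by tensoring $\Pi_Q$ with the element $z_j^*\in H^1(Z,\Lambda)$ of the dual basis. For $x\in\Q_q^\times$, write $\Kum(x)\in H^1(\Gamma_w,\Lambda(1))$ for its Kummer class. For $z\in Z$, the class $\Kum(z_{w,i})$ is well defined.

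\begin{proposition}\label{local}
\emph{(i)} The ring $\cP$ acts on $\Pi_Q$ through $\psi:\cP\to R$.

\emph{(ii)} The morphism $L_{ii}$ vanishes after forgetting $\Gamma_w$, and
\[
\kappa(L_{ii})=\pm\sum_j\Kum\bigl((z_j)_{w,i}\bigr)\otimes\xi_j.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{ordinary} we may compute on $\cU_\infty$. By the geometric lemma, the $\mathsf N_v$-coinvariants of $\RG_c(\cU_\infty,\Lambda)$ have a functorial filtration with graded pieces $(D_i)_{\mathsf N_v\cap P_i}$. Applying the remaining operations in $\Phi$, we obtain a filtration of $H_Q[-d]$ with graded pieces $C_i$. Lemma \ref{igusa}(i) continues to describe the Weil action on $H^*(C_i)$.

As $\mu_p\subset E_w$, the group $\Gamma_w$ has a normal subgroup $\Gamma'_w$ of pro-order prime to $p$ with pro-$p$ quotient. Since we have completed at $\bar\psi$, this subgroup acts on $H^*(C_i)$ by the Teichm\"uller lift of $\bar\psi_{w,i}$. These characters are distinct, and taking isotypic parts under $\Gamma'_w$ is exact. Hence $C_i\simeq H_i[-d]$ canonically. The Weil group acts on $H_i$ both by $\psi_{w,i}$ and through $T_{v,i}$. Comparing the two descriptions proves (i).

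Represent $\lambda_i$ by a $2$-extension of $\Lambda$-flat smooth modules for the pro-$p$ completion of $\Gamma_w\times\GL(V_{w,i})$. The groups $\mathsf N_v\cap P_i$, $T'_v$ and $\Gamma'_w$, and the factors of $\GG$ away from $v$, act trivially on these modules. Tensoring with them therefore commutes with the passage from $D_i$ to $C_i\simeq H_i[-d]$. Lemma \ref{igusa}(ii) gives
\[
L_{ii}=\pm\,\mathrm{id}_{H_i}\otimes\lambda_i|_{\Gamma_w\times Z}.
\]

It remains to compute the Flach class of $\lambda_i$ on $\Gamma_w\times Z$. Write $\theta_i$ as the product of a character of $\Gamma_w$ and of $z\mapsto z_{w,i}$, after lifting $Z\to T_v/T'_v$ to $T_v$. The boundary of the first factor is inflated from $\Gamma_w$, so its Flach class is zero. As $Z$ is free, there is a homomorphism $b:Z\to\bar\Q_q^\times$ with $b(z)^{p^m}=z_{w,i}$. The boundary of the second factor is then the cocycle
\[
\bigl((\sigma,z),(\sigma',z')\bigr)\longmapsto\sigma b(z')/b(z').
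\]
It is trivial on $Z$, and its class in $H^1(\Gamma_w,H^1(Z,\Lambda(1)))$ is $\pm\sum_j\Kum((z_j)_{w,i})\otimes z_j^*$. Tensoring a $Z$-equivariant section for $\lambda_i$ with $H_i$ gives a section for $L_{ii}$. The formula follows.
\end{proof}

\begin{corollary}\label{level}
For $Q\subset Q'$ there is an isomorphism of $R_Q[G]$-modules $R_Q\otimes_{R_{Q'}}M_{Q'}\simeq M_Q$.
\end{corollary}

\begin{proof}
We may assume $Q'=Q\cup\{v\}$. Lemma \ref{jacquet} and Corollary \ref{middle} give $H_{Q'}^{\Delta_v}\simeq H_Q$. This isomorphism respects $\Gal_E\times G$ and $\TT^{Q'}$, hence also $R_{Q'}$. By Proposition \ref{local}(i), the group $\Delta_v$ acts through $\psi$. Finally, the elements $\psi(t)-1$ with $t\in\Delta_v$ generate the kernel of $R_{Q'}/p^m\to R_Q/p^m$.
\end{proof}

\section{The reciprocity law for completed cohomology}\label{reciprocity}

Let $Q$ be sufficient, and let $y:R\to B$ be a local homomorphism to a finite local $\Lambda$-algebra. A continuous $\Lambda$-derivation $\delta:R\to B$ defines a cocycle
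\[
c_\delta:\Gal_E\to\ad\rho_Q\otimes_RB,\qquad c_\delta(\gamma)=\delta(\rho_Q(\gamma))\,y(\rho_Q(\gamma))^{-1}.
\]

\begin{theorem}\label{connection}
Suppose that $c_\delta$ is a coboundary at every place of $E$ above $S$. Then there is a continuous, $\Lambda$-linear and $G$-equivariant map $\nabla:M_Q\to B\otimes_RM_Q$ such that
\[
\nabla(r\mu)=r\nabla(\mu)+\delta(r)\otimes\mu\qquad(r\in R,\ \mu\in M_Q).
\]
\end{theorem}

\begin{proof}
Write $\Pi=\Pi_Q$. The ring $\cP$ acts on $\Pi$ through its surjection onto $R$, and (H) gives $H^0(\Gal_E,\ad(1))=0$. Proposition \ref{formal} therefore applies to $L$. For each map $f:\cW\to\Pi$ from a test complex, it gives a continuous class
\[
\kappa_f\in H^1(E,\ad\rho_Q(1)\otimes_R\fX_f).
\]

We first check that $\kappa_f$ is unramified at a finite place $w$ not above $S\cup Q$. The complex $C$ of Part \ref{flach} is $\Phi(\mathcal K)[d]$, where $\mathcal K$ is the fibre of $c_1(\omega)$. By Proposition \ref{models}(i), the complex $\mathcal K$ extends to the smooth projective models at $w$, equivariantly for $G\times\prod_{v\in Q}\bU(F_v)$. Its cohomology sheaves are lisse. Before localization at $\fm$, smooth and proper base change thus shows that inertia acts trivially on $C$ in $\bD$. The functor $\Hom_\bD(\cW,-)$ commutes with this localization. Hence inertia acts trivially on $\Hom_\bD(\cW,C)$, and $\kappa_f$ vanishes on it.

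Now consider
\[
\mathrm{tr}(c_\delta\cup\kappa_f)\in H^2\bigl(E,(B\otimes_R\fX_f)(1)\bigr).
\]
The group $B\otimes_R\fX_f$ is finite, with trivial Galois action. The local invariants of this class lie in $B\otimes_R\fX_f$, and their sum is zero by class field theory. They vanish above $S$ by hypothesis. They vanish outside $S\cup Q$ because both factors are unramified there.

Let $w\mid v\in Q$. On $\Gamma_w$ the cocycle $c_\delta$ is cohomologous to the diagonal cocycle with entries $c_i=\delta\psi_{w,i}/\psi_{w,i}$. Only the classes $\kappa(L_{ii})$ contribute to the trace. Local class field theory gives $\mathrm{inv}_w(c_i\cup\Kum(x))=\pm c_i(\Art x)$. By Proposition \ref{local}(ii), the invariant at $w$ is
\[
\pm\sum_j\Bigl(\sum_ic_i\bigl(\Art(z_j)_{w,i}\bigr)\Bigr)\otimes\xi_j.
\]
By \eqref{psi}, the inner sum is the value of $-\delta\psi/\psi$ on the $v$-component of $z_j$. It is the same for $w$ and for $w^c$. Put $a(z)=\delta\psi(z)/\psi(z)$ for $z\in Z$. Summing over all places and dividing by $\pm2$, we find
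\begin{equation}\label{sum}
\sum_ja(z_j)\otimes\xi_j=0\quad\text{in }B\otimes_R\fX_f,\text{ for every }f.
\end{equation}

Let $\Pi_B=\Hom_R(B,\Pi)$, an admissible module with Pontryagin dual $B\otimes_RM_Q$. For $b\in B$ let $e_b:\Pi_B\to\Pi$ be evaluation at $b$. The class $\xi=\sum_j\xi_j\circ e_{a(z_j)}$ is represented by the $G$-module $\Pi\oplus\Pi_B$ with the action
\[
z(x,\varphi)=\bigl(zx+z\varphi(a(z)),\,z\varphi\bigr).
\]
Given a map $g:\cW\to\Pi_B$ from a test complex, let $f:\bigoplus_{b\in B}\cW\to\Pi$ have components $e_b\circ g$. The map $b\otimes\xi'\mapsto\xi'\circ e_b\circ g$ factors through $B\otimes_R\fX_f$. Hence \eqref{sum} gives $\xi\circ g=0$. By Lemma \ref{phantom}, the extension splits.

A section has the form $\varphi\mapsto(u(\varphi),\varphi)$, where $u:\Pi_B\to\Pi$ is $\Lambda[G]$-linear and satisfies
\[
u(r\varphi)-ru(\varphi)=\varphi(\delta r)
\]
for $r\in\psi(Z)$. The elements $r$ satisfying this identity for all $\varphi$ form a closed $\Lambda$-subalgebra of $R$, which must be all of $R$. The Pontryagin dual of $-u$ is the required map.
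\end{proof}

\begin{remark}
On an open modular curve the discriminant trivializes a power of the Hodge bundle. This trivialization fails to be Hecke equivariant, and the failure is measured by the units $\Delta(z)/\Delta(qz)$ used in \cite{Fl}. This analogy explains our terminology. The construction above needs no trivialization, so it is available on projective varieties of any dimension.
\end{remark}

\section{Locality at the bad places}\label{locality}

A \emph{coefficient ring} is a local $W$-algebra of finite cardinality with residue field $k$. A lift $\rho$ of $\bar r$ to a coefficient ring $A$ has \emph{level} $N$ if it is unramified outside $S$ and a finite set $Q$ of Taylor--Wiles places of level $N$. If $p^mA=0$ with $m\leq N$, put
\[
M(\rho)=A\otimes_{R_Q}M_Q.
\]
By Corollaries \ref{middle} and \ref{level}, this compact $A[G]$-module does not depend on $m$ or $Q$. Its formation commutes with change of coefficient ring.

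To use the connection we need families that are constant at $S$. They are supplied by the usual Poitou--Tate argument.

\begin{lemma}\label{lift}
Let $B\to B'$ be a surjection of coefficient rings, and suppose that $p^N$ kills the group $1+\fm_B$. Let $Q$ be a sufficient set of level $N$, and $\rho'$ a lift to $B'$ unramified outside $S\cup Q$. For each $v\in S$ let $r_v$ be a lift of $\rho'|_{\Gal_{F_v}}$ to $B$. Then $\rho'$ has a lift to $B$, unramified outside $S\cup Q$, whose restriction at each $v\in S$ is conjugate to $r_v$ under the kernel of $\GL_n(B)\to\GL_n(B')$.
\end{lemma}

\begin{proof}
By induction, assume that the kernel of $B\to B'$ has length one. Put $\Gamma=\Gal_{F,S\cup Q}$ and consider the Poitou--Tate sequence
\[
H^1(\Gamma,\ad)\to\bigoplus_{S\cup Q}H^1(F_v,\ad)\to H^1(\Gamma,\ad(1))^\vee\to H^2(\Gamma,\ad)\to\bigoplus_{S\cup Q}H^2(F_v,\ad).
\]
As $Q$ is sufficient, the summands indexed by $Q$ already surject onto the middle term. Hence the last arrow is injective, and $H^1(\Gamma,\ad)$ surjects onto $\bigoplus_SH^1(F_v,\ad)$.

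At a place of $Q$, the representation $\rho'$ is a sum of residually unramified tame characters. They lift to $B$, because $p^N$ divides $q-1$ and kills $1+\fm_B$. The obstruction to lifting $\rho'$ is thus trivial at $Q$ and at $S$, hence zero. Choose a lift. Its differences from the $r_v$ can be corrected by a global cocycle.
\end{proof}

We can now prove the main theorem, under the hypotheses of Part \ref{varieties}. We say that an ideal $\fa$ has \emph{nilpotent divided powers} if it has divided powers $\alpha\mapsto\alpha^{[j]}$ such that, for each $\alpha\in\fa$, one has $\alpha^{[j]}=0$ for large $j$.

\begin{theorem}\label{main}
Let $A$ be a coefficient ring and $\fa\subset\fm_A$ an ideal with nilpotent divided powers. There is an integer $N$, depending only on $(A,\fa)$, with the following property. Let $\rho,\rho'$ be lifts of $\bar r$ to $A$ of level $N$. Assume that $\rho\equiv\rho'\pmod\fa$, and that for each $v\in S$ their restrictions to $\Gal_{F_v}$ are conjugate under $1+M_n(\fa)$. Then
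\[
M(\rho)\simeq M(\rho')
\]
as compact $A[G]$-modules, by an isomorphism that is the identity modulo $\fa$.
\end{theorem}

\begin{proof}
Choose generators $\alpha_1,\dots,\alpha_h$ of $\fa$, and an integer $m$ with $p^mA=0$ and $\alpha_i^{p^m}=0$ for all $i$. Put
\[
B=A[x_1,\dots,x_h]/(x_1^{p^m},\dots,x_h^{p^m}),\qquad B'=A\times_{A/\fa}A.
\]
The $A$-algebra map $B\to B'$ sending $x_i$ to $(0,\alpha_i)$ is onto. Choose $N\geq m$ such that $p^N$ kills $1+\fm_B$. By Lemma \ref{chebotarev}, there is a sufficient set $Q$ of level $N$ such that $\rho$ and $\rho'$ are unramified outside $S\cup Q$.

The pair $(\rho,\rho')$ is a lift to $B'$. At each $v\in S$ it is conjugate to the constant lift $(\rho,\rho)$. Lifting the conjugating matrices to $B$ and applying Lemma \ref{lift}, we obtain a global lift $\rho_B$. It specializes to $\rho$ at $x=0$ and to $\rho'$ at $x=\alpha$, and
\[
\rho_B|_{\Gal_{F_v}}=g_v\,\rho|_{\Gal_{F_v}}\,g_v^{-1}\qquad(v\in S)
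\]
for some $g_v\in\GL_n(B)$.

Let $y:R_Q/p^m\to B$ classify $\rho_B$. The operators $\partial_i=\partial/\partial x_i$ are derivations of $B$, since $p^mA=0$. The cocycle attached to $\partial_i\circ y$ is cohomologous to $(\partial_i\rho_B)\rho_B^{-1}$. Above $v\in S$, this is the coboundary of $-(\partial_ig_v)g_v^{-1}$. Theorem \ref{connection} therefore gives a map $\nabla$. The formula
\[
\nabla_i(b\otimes\mu)=\partial_ib\otimes\mu+b\nabla(\mu)
\]
defines a continuous $A[G]$-linear endomorphism of $M(\rho_B)$ satisfying the Leibniz rule for $\partial_i$.

We pass from $x=0$ to $x=\alpha$ one coordinate at a time, so the $\nabla_i$ need not commute. Specialize all variables except $x=x_i$, and write $\alpha=\alpha_i$. We are left with a module $M$ and an $A[G]$-linear operator $\nabla_i$ such that $\nabla_ix-x\nabla_i=1$. Consider the finite sums
\[
\tau(\mu)=\sum_j\alpha^{[j]}\nabla_i^j\mu\bmod x,\qquad\tau'(\mu)=\sum_j(-\alpha)^{[j]}\nabla_i^j\mu\bmod(x-\alpha).
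\]
The identities $\nabla_i^jx=x\nabla_i^j+j\nabla_i^{j-1}$ and $j\alpha^{[j]}=\alpha\,\alpha^{[j-1]}$ give $\tau(x\mu)=\alpha\tau(\mu)$ and $\tau'(x\mu)=0$. Thus $\tau$ and $\tau'$ define $A[G]$-linear maps between $M/(x-\alpha)M$ and $M/xM$, in opposite directions. Both are the identity modulo the nilpotent ideal $\fa$. Their composites are therefore automorphisms, and $\tau$ is an isomorphism.
\end{proof}

Let $\cO$ be the ring of integers of a totally ramified extension of $W[1/p]$ of degree $e<p-1$. Other residue fields are covered by enlarging $k$. The maximal ideal of $\cO/p^m$ has nilpotent divided powers. Let $N_m\geq m$ be the corresponding integer in Theorem \ref{main}, chosen increasing with $m$. Let $\widetilde H$ be the $p$-adic completion of $\varinjlim_{K_S}H^d(X_{K_SK^\emptyset},\cO)_\fm$, with $p$ inverted.

\begin{corollary}\label{banach}
Let $r=(r_v)_{v\in S}$ be any family of deformations to $\cO$ of the restrictions $\bar r|_{\Gal_{F_v}}$.

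\emph{(i)} For every $m$ there are global lifts $\rho_m$ to $\cO/p^m$, of level $N_m$, whose local deformations at $S$ are $r\bmod p^m$.

\emph{(ii)} There is a compact $\cO[G]$-module $M(r)$, unique up to isomorphism, such that $M(r)/p^m\simeq M(\rho_m)$ for every $m$ and for every such $\rho_m$.

\emph{(iii)} Let $\Pi(r)=\Hom^{\mathrm{cts}}_\cO(M(r),\cO[1/p])$, a unitary Banach representation of $G$. If $\rho$ is a deformation to $\cO$, unramified outside $S$ and with local deformations $r$, then its Hecke eigenspace in $\widetilde H$ is isomorphic to $\rho\otimes\Pi(r)$ as a representation of $\Gal_E\times G$.
\end{corollary}

\begin{proof}
Assertion (i) is Lemma \ref{lift} with $B'=k$, applied to a sufficient set of large level. Theorem \ref{main} shows that $M(\rho_m)$ is independent of the choice of $\rho_m$. It also gives isomorphisms $M(\rho_{m+1})/p^m\simeq M(\rho_m)$. Let $M(r)$ be the inverse limit.

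Suppose that $M'$ also satisfies (ii). The isomorphisms $M'/p^m\to M(r)/p^m$ form a nonempty profinite set, because the Pontryagin duals are admissible. By compactness they can be chosen compatibly, which proves uniqueness. For (iii), take $Q=\emptyset$ and $\rho_m=\rho\bmod p^m$, and pass to the limit in Proposition \ref{typic}.
\end{proof}

\begin{remark}
Patch the framed versions of $R_Q$ and $M_Q$ along sufficient sets of bounded size and growing level, as in \cite[\S2]{Six} or \cite[\S\S8--9]{Sc}. Let $R_\infty$ and $M_\infty$ be the limits, and let $y:R_\infty\to\cO$ be a point with local deformations $r$. Modulo $p^m$, the fibre of $M_\infty$ at $y$ is patched from modules $M(\rho_m)$ as in (i). These are all isomorphic, so the fibre is $M(r)$. It depends neither on the Taylor--Wiles sets, nor on the ultrafilter, nor on the patching variables of $y$.
\end{remark}

\begin{remark}
Theorem \ref{main} also applies over arbitrarily ramified coefficient fields, with $\fa$ generated by an element of valuation greater than $v(p)/(p-1)$. It applies over any coefficient ring when $\fa^2=0$. Thus the self-extension of $M(\rho)$ attached to a first-order deformation of $\rho$ of large level depends only on the restrictions of that deformation at $S$.
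\end{remark}

\begin{remark}\label{limits}
We have not proved that $M(r)$ is purely local. It may still depend on the residual datum $(E/F,V,S,\bar r)$, and the family $r$ includes the places of $S$ that do not divide $p$. Corollary \ref{banach} is not proved for $e\geq p-1$, where the Taylor series above need not converge. We do not show that $\Pi(r)\neq0$ for every $r$. Finally, our patched module comes from a group of signature $(n-1,1)$, whereas that of \cite{Six} comes from a definite group, and we have not compared the two.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bo} P. Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).
\bibitem{Seven} C. Breuil, F. Herzig, Y. Hu, K. Kozio\l, S. Morra, B. Schraen, S. W. Shin, \emph{To be or not to be local}, arXiv:2606.28818.
\bibitem{Six} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas, S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
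\bibitem{CHZ} A. Caraiani, L. Hamann, M. Zhang, \emph{Intersection cohomology of Igusa stacks}, arXiv:2607.25889.
\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem{Ca} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem{CH} G. Chenevier, M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).
\bibitem{CPS} E. Cline, B. Parshall, L. Scott, \emph{Cohomology of finite groups of Lie type, I}, Publ. Math. IH\'ES 45 (1975).
\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
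\bibitem{DL} A. Dotto, D. Le, \emph{Diagrams in the mod $p$ cohomology of Shimura curves}, Compos. Math. 157 (2021).
\bibitem{Em} M. Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\GL_{2/\Q}$}, preprint (2011).
\bibitem{EGS} M. Emerton, T. Gee, D. Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. 200 (2015).
\bibitem{Fl} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).
\bibitem{HN} T. Haines, B. C. Ng\^o, \emph{Nearby cycles for local models of some Shimura varieties}, Compos. Math. 133 (2002).
\bibitem{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151 (2001).
\bibitem{Hu} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg (1996).
\bibitem{KT} C. Khare, J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
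\bibitem{Ko} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).
\bibitem{Ne} J. Nekov\'a\v r, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{Pi} R. Pink, \emph{On $\ell$-adic sheaves on Shimura varieties and their higher direct images in the Baily--Borel compactification}, Math. Ann. 292 (1992).
\bibitem{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).
\bibitem{Sc} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem{Sh} S. W. Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W. Goldring, Compos. Math. 150 (2014).
\bibitem{St} B. Stroh, \emph{Sur une conjecture de Kottwitz au bord}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
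\bibitem{Wed} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).
\bibitem{We} T. Weston, \emph{Algebraic cycles, modular forms and Euler systems}, J. Reine Angew. Math. 543 (2002).
\end{thebibliography}

\end{document}
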